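\documentclass[11pt]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\vu}{{\vec u}}
\newcommand{\vv}{{\vec v}}
\newcommand{\vw}{{\vec w}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BT}{{\mathbb T}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\BP}{{\mathbb P}}
\DeclareMathOperator{\Var}{Var}

\title[Simple spectrum and rank one]{Simple Spectrum Does Not Imply Funny Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{funny rank one, simple spectrum, approximate transitivity, Gaussian actions, Poisson suspensions}
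\subjclass[2020]{37A15, 37A30, 37A35, 37A50}

\begin{document}
\maketitle

\section{Introduction}

A standard way to prove that a measure preserving transformation has simple spectrum is to show that it is rank one \cite{Bax}. This does not always work: del Junco \cite{dJ} showed that the Morse transformation has simple spectrum but is not rank one. However, the passage from towers to simple spectrum makes no use of the fact that the levels of a tower are indexed by an interval. It applies equally to {\em funny rank one}, a notion proposed by Thouvenot and studied by Ferenczi \cite{F1}, in which other finite index sets are allowed. It also applies to $\BZ^d$ actions \cite{RS}. The resulting class is much larger, and contains transformations that are not loosely Bernoulli \cite{F1}. A long-standing question, usually attributed to Thouvenot, asks whether it contains every ergodic transformation with simple spectrum (see \cite{F2}, \cite{AL2}).

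The difficulty is that an obstruction has to work for all tower shapes at once. The known obstructions go through {\em approximate transitivity}, a property introduced by Connes and Woods \cite{CW} that follows from funny rank one and implies zero entropy. Dooley and Quas \cite{DQ} gave a necessary condition for it in terms of the measures of Hamming balls, and used this to find a zero entropy transformation that is not approximately transitive. El Abdalaoui and Lema\'nczyk \cite{AL1} found further examples, including some of finite spectral multiplicity and some Gaussian ones. They pointed out that all the known examples have a Lebesgue component in their spectrum. In \cite{AL2} they obtained actions with simple spectrum that are not approximately transitive, but only for certain torsion groups. To our knowledge the case of a single transformation has remained open. (A transformation with simple Lebesgue spectrum was recently announced in \cite{O}. We make no use of it.)

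In this paper we answer the question in the negative. Our main result, Theorem~\ref{main}, gives for every $d\ge1$ a mixing $\BZ^d$ action with simple singular spectrum that is not funny rank one. No nontrivial factor of this action is even locally funny rank one, and none is approximately transitive. The reason is that every tower with many levels, whatever its shape, is almost independent of any set fixed in advance.

We also settle a companion question. De la Rue \cite{dlR} proved that an ergodic Gaussian transformation is never locally rank one. We show in Theorem~\ref{poisson} that the same is true of ergodic Poisson suspensions, so that none of them has finite rank. Spectral multiplicity cannot decide this, since a Poisson suspension can have simple spectrum \cite[Theorem 7.3]{Da}. Our proof covers rectangular towers in $\BZ^d$ of any eccentricity, and it includes de la Rue's theorem.

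The proof of the main result shares an observation with the argument that Robinson and \c Sahin \cite{RS} used to bound directional entropy. The level of a tower that contains a point determines the name of that point on any window lying inside the tower, and for a tower of shape $R$ the level carries only about $\log|R|$ units of information. They compare $\log|R|$ with the length of the window. For the main result we compare it instead with the effective number of independent observations on $R$, a quantity that makes sense for every shape. For a Gaussian action this number is much larger than $\log|R|$ as soon as the correlations are $o(1/\log|\vv|)$, and such a slow rate turns out to be compatible with simple spectrum. For Poisson suspensions we keep only the modulus of the Fourier transform of a name. This modulus is determined by the approximate position of the level, so the cost $\log|R|$ drops to a constant.

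The paper is arranged as follows. Section~\ref{s:basic} fixes notation and collects the facts we quote. In Section~\ref{s:rank} we define the rank properties under study and describe the spectral measures we use. Section~\ref{s:main} contains the main results and their proofs, except for the construction of the spectral measure, which is postponed to Section~\ref{s:last}.

\section{Basic definitions and a review of Gaussian and Poisson actions}\label{s:basic}

\subsection{Shapes}

We call a nonempty finite set $R\subseteq\BZ^d$ a {\em shape}, and a product of $d$ intervals a {\em rectangle}. Shapes $R_j$ form a {\em F\o lner sequence} if $|R_j\triangle(R_j+\vv)|=o(|R_j|)$ for each $\vv\in\BZ^d$. We write $|\vv|=\max_i|v_i|$, $\BT^d=\BR^d/\BZ^d$ and $e(t)=e^{2\pi it}$. The Fourier coefficients of a measure $\sigma$ on $\BT^d$ are $\hat\sigma(\vv)=\int e(\vv\cdot\theta)\,d\sigma(\theta)$.

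\subsection{Towers}

Throughout, $T$ is a measure preserving $\BZ^d$ action on a nonatomic Lebesgue probability space $(X,\cA,\mu)$. Suppose that $\mu(B)>0$ and that the sets $T^\vv B$, $\vv\in R$, are pairwise disjoint. These sets are the {\em levels} of a {\em tower} with shape $R$ and {\em base} $B$, and their union $U$ is its {\em support}. We identify the tower with the partition $\cP$ of $X$ into the levels and $X\setminus U$. Its entropy satisfies
\begin{equation}\label{towerent}
|R|\,\mu(B)\log\frac1{\mu(B)}\le H(\cP)\le\log(|R|+1).
\end{equation}

A {\em factor} is an invariant sub-$\sigma$-algebra. A nontrivial factor of a weakly mixing action is nonatomic.

\subsection{Gaussian actions}

Let $\sigma$ be a symmetric probability measure on $\BT^d$. Let $X=\BR^{\BZ^d}$, with coordinate functions $\xi_\vv$, and let $\mu$ be the centered Gaussian measure with $\int\xi_\vv\xi_\vw\,d\mu=\hat\sigma(\vv-\vw)$. The {\em Gaussian action} $T_\sigma$ is the shift, so that $\xi_\vw\circ T_\sigma^\vv=\xi_{\vw+\vv}$. It is weakly mixing if $\sigma$ is nonatomic, and it is mixing if $\hat\sigma(\vv)\to0$ as $|\vv|\to\infty$. The Wiener--It\^o decomposition identifies the complex space $L^2(\mu)$ with
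\begin{equation}\label{fock}
\bigoplus_{k\ge0}L^2_{\rm sym}\big((\BT^d)^k,\sigma^{\otimes k}\big),
\end{equation}
where composition with $T_\sigma^\vv$ acts on the $k$th summand as multiplication by $e(\vv\cdot(\theta_1+\dots+\theta_k))$. See \cite[Chapter 14]{CFS} and \cite[Chapter 4]{J}.

\subsection{Poisson suspensions}\label{s:poisson}

Let $\tau$ be a measure preserving $\BZ^d$ action on a nonzero standard $\sigma$-finite measure space $(Y,\nu)$. Its {\em Poisson suspension} acts on the Poisson point process of intensity $\nu$ by applying $\tau^\vv$ to every point. Its Koopman representation is the sum of the symmetric tensor powers of that of $\tau$ (see \cite{Roy}).

If the suspension is ergodic, then $\tau$ has no invariant set of finite positive measure, since the number of points in such a set would be a nonconstant invariant function. Conversely, suppose there is no such set. Then $L^2(\nu)$ has no nonzero finite dimensional invariant subspace, because for an orthonormal basis $h_1,\dots,h_n$ of one, the integrable function $\sum|h_i|^2$ would be invariant. Hence the suspension is weakly mixing. In particular, an ergodic suspension is weakly mixing, and it remains so when $\nu$ is replaced by $\nu/k$.

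\subsection{Two inequalities}

\begin{lem}[Gaussian concentration, {\cite[Theorem 5.5]{BLM}}]\label{conc}
Let $Z$ be a standard Gaussian vector in $\BR^n$ and let $\Psi:\BR^n\to\BR$ be $L$-Lipschitz for the Euclidean norm. Then for all real $s$,
\begin{equation*}
\BE\exp\big(s(\Psi(Z)-\BE\Psi(Z))\big)\le\exp(s^2L^2/2).
\end{equation*}
\end{lem}

\begin{lem}[Efron--Stein, {\cite[Theorem 3.1]{BLM}}]\label{es}
Let $\Psi$ be a square integrable function of independent random elements $Z_1,\dots,Z_k$, and let $\Psi_i$ be obtained from $\Psi$ by replacing $Z_i$ with an independent copy. Then
\begin{equation*}
\Var\Psi\le\sum_{i=1}^k\BE\big[\max(\Psi-\Psi_i,0)^2\big].
\end{equation*}
\end{lem}

\section{Rank one and simple spectrum}\label{s:rank}

Since our results are negative, we use the least restrictive definitions. The towers need not refine one another, and the shapes need not form a F\o lner sequence.

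\begin{defn}\label{rank}
Let $\cR=\{R_j\}$ be a sequence of shapes. The action $T$ is {\em locally $\cR$ rank one} if there are $a>0$ and towers $\cP_j$, with shapes $R_j$, bases $B_j$ and supports $U_j$, such that $\mu(U_j)\ge a$ and the following holds. For every $A\in\cA$ there are unions $A_j$ of levels of $\cP_j$ with
\begin{equation*}
\mu\big((A\cap U_j)\triangle A_j\big)\to0.
\end{equation*}
If in addition $\mu(U_j)\to1$, then $T$ is {\em $\cR$ rank one}. We call $T$ {\em (locally) funny rank one} if it is (locally) $\cR$ rank one for some $\cR$.
\end{defn}

When $d=1$ and the shapes are intervals, these are the usual notions of local rank one and rank one. An action has {\em finite rank} if all sets can be approximated by the levels of a bounded number of disjoint towers. Keeping the tower of largest measure shows that finite rank implies local rank one, with shapes of the same kind.

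\begin{lem}\label{approx}
The towers in Definition~\ref{rank} satisfy $|R_j|\to\infty$, and for every $f\in L^2(\mu)$,
\begin{equation}\label{l2}
\int_{U_j}|f-\BE(f\mid\cP_j)|^2\,d\mu\to0.
\end{equation}
\end{lem}

\begin{proof}
Suppose $\mu(B_j)\ge\beta>0$ along a subsequence, and divide $X$ into finitely many sets of measure less than $\beta/2$. For each of these sets the approximating union of levels is eventually empty along the subsequence. This contradicts $\mu(U_j)\ge a$. Hence $\mu(B_j)\to0$ and $|R_j|\to\infty$.

For $f=1_A$ the integral in (\ref{l2}) is at most $\mu((A\cap U_j)\triangle A_j)$, because the mean is the best constant approximation on each level. The general case follows since the maps $f\mapsto1_{U_j}(f-\BE(f\mid\cP_j))$ are linear contractions of $L^2(\mu)$.
\end{proof}

\begin{defn}[\cite{CW}]\label{at}
The action $T$ is {\em approximately transitive} if, for all nonnegative $f_1,\dots,f_k\in L^1(\mu)$ and all $\eta>0$, there are a nonnegative $\phi\in L^1(\mu)$ and finitely supported functions $\lambda_i:\BZ^d\to[0,\infty)$ with
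\begin{equation}\label{ateq}
\Big\|f_i-\sum_\vv\lambda_i(\vv)\,\phi\circ T^{-\vv}\Big\|_1<\eta,\qquad i=1,\dots,k.
\end{equation}
\end{defn}

If the $f_i$ are probability densities, we may take $\phi$ to be a probability density and the $\lambda_i$ to be probability vectors, since normalizing at most doubles the error. A funny rank one action is approximately transitive, with $\phi=1_{B_j}$ for large $j$.

Our examples get their simple spectrum from arithmetic instead of from towers. A set $K\subseteq\BT^d$ is {\em independent} if a relation $\sum_{i=1}^mq_i\theta_i=0$, with $q_i\in\BZ$ and distinct $\theta_i\in K$, forces all $q_i=0$. The next result is classical (see \cite[Chapter 14]{CFS}), and we include the short proof for general $d$.

\begin{prop}\label{simple}
Let $\sigma_0$ be a nonatomic probability measure on a compact independent set $K\subseteq\BT^d$, and let $\sigma(E)=\frac12(\sigma_0(E)+\sigma_0(-E))$. Then $T_\sigma$ has simple spectrum, and its maximal spectral type is singular.
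\end{prop}

\begin{proof}
For $\sigma^{\otimes k}$-almost every $(\theta_1,\dots,\theta_k)$ we have $\theta_i=\pm\zeta_i$ with distinct $\zeta_i\in K$. By independence, the sum of such a tuple determines both $k$ and the set $\{\theta_1,\dots,\theta_k\}$. So every symmetric function of the tuple is a function of its sum, and the $k$th summand of (\ref{fock}) is $L^2(\BT^d,\sigma^{*k})$, with $\vv$ acting as multiplication by $e(\vv\cdot\theta)$. For the same reason the measures $\sigma^{*k}$, $k\ge0$, are mutually singular. Thus the spectrum is simple.

All the $\sigma^{*k}$ are carried by the $\sigma$-compact group generated by $K$. If this group had positive Haar measure it would be open, and hence equal to $\BT^d$. But by independence it is torsion free.
\end{proof}

Newton \cite{N} showed that a Gaussian transformation with simple spectrum can be mixing. We need a rate of mixing.

\begin{thm}\label{measure}
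For every $d\ge1$ there are $c>0$ and a nonatomic probability measure $\sigma_0$ on a compact independent subset of $\BT^d$ such that
\begin{equation*}
|\hat\sigma_0(\vv)|\le\exp\big(-c\sqrt{\log|\vv|}\big)
\end{equation*}
for all sufficiently large $|\vv|$.
\end{thm}

We prove Theorem~\ref{measure} in Section~\ref{s:last}.

\section{Decay conditions, divisibility and rank}\label{s:main}

Our first result says that a very slow decay of correlations already prevents the towers of a Gaussian action from approximating any nontrivial set.

\begin{thm}\label{gauss}
Let $T=T_\sigma$ be a Gaussian $\BZ^d$ action such that
\begin{equation}\label{decay}
\lim_{|\vv|\to\infty}\hat\sigma(\vv)\log|\vv|=0.
\end{equation}
\begin{enumerate}
\item[(a)] For every $A\in\cA$ and $\eta>0$ there is $N_0$ such that every tower, with base $B$ and shape $R$ satisfying $|R|\ge N_0$, has
\begin{equation*}
\sum_{\vv\in R}\big|\mu(A\cap T^\vv B)-\mu(A)\mu(B)\big|<\eta.
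\end{equation*}
\item[(b)] No nontrivial factor of $T$ is locally funny rank one.
\item[(c)] No nontrivial factor of $T$ is approximately transitive.
\end{enumerate}
\end{thm}

The main result follows from this.

\begin{thm}\label{main}
For every $d\ge1$ there is a free mixing $\BZ^d$ action with simple singular spectrum, no nontrivial factor of which is locally funny rank one or approximately transitive. In particular, there is a transformation with simple spectrum that is not funny rank one.
\end{thm}

\begin{proof}
Take $\sigma_0$ from Theorem~\ref{measure} and define $\sigma$ as in Proposition~\ref{simple}. Then $T_\sigma$ has simple singular spectrum. Since $\hat\sigma$ is the real part of $\hat\sigma_0$, condition (\ref{decay}) holds. So $T_\sigma$ is mixing and Theorem~\ref{gauss} applies. The action is free because each $T_\sigma^\vv$ with $\vv\ne\vec0$ is a mixing transformation of a nonatomic space.
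\end{proof}

\noindent{\bf Comment.} It matters that (\ref{decay}) is so weak. If $\hat\sigma$ decays polynomially, then for all large even $k$ the measure $\sigma^{*k}$ has a continuous density that is positive at $0$, and the spectrum of $T_\sigma$ is not simple.

\medskip

For rectangular towers no decay is needed, and the Gaussian structure can be replaced by the following property.

\begin{defn}
A real function $f$ with $\int f\,d\mu=0$ and $\int f^2\,d\mu=1$ is {\em divisible} if, for every $k\ge1$, the process $(f\circ T^\vv)_{\vv\in\BZ^d}$ has the law of a sum of $k$ independent copies of some centered, square integrable, weakly mixing stationary process.
\end{defn}

\begin{example}\label{examples}
For a Gaussian action with $\sigma$ nonatomic, $\xi_{\vec0}$ is divisible: use copies of $k^{-1/2}\xi$. For an ergodic Poisson suspension, let $n_A$ be the number of points in a set $A$ with $0<\nu(A)<\infty$. Then $(n_A-\nu(A))/\sqrt{\nu(A)}$ is divisible. Indeed, the Poisson process is the superposition of $k$ independent Poisson processes of intensity $\nu/k$, and these are weakly mixing by Section~\ref{s:poisson}.
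\end{example}

\begin{thm}\label{poisson}
A $\BZ^d$ action that has a divisible function is not locally $\cR$ rank one for any F\o lner sequence $\cR$ of rectangles. In particular, an ergodic Poisson suspension of a transformation is never locally rank one, and so never has finite rank.
\end{thm}

\subsection{Entropy preliminaries}

In this subsection and the next, $T=T_\sigma$ satisfies (\ref{decay}). Put
\begin{equation*}
\Lambda(N)=\sup_{|F|\le N}\ \sum_{\vv\in F}|\hat\sigma(\vv)|,
\end{equation*}
where $F$ ranges over shapes. The vectors with $|\vv|\le N^{1/(2d)}$ contribute at most $3^d\sqrt N$ to the sum. By (\ref{decay}), the other terms are uniformly $o(1/\log N)$. Hence $\Lambda(N)=o(N/\log N)$.

A {\em test function} is a function $g=G((\xi_\vw)_{\vw\in W})$, where $W$ is a shape and $G:\BR^W\to[0,1]$ is $L$-Lipschitz for some $L>0$. Every indicator function is an $L^1$ limit of test functions. To see this, approximate the set by a cylinder over a compact set $C\subseteq\BR^W$, and take $G=\max(0,1-L\,{\rm dist}(\cdot,C))$ with $L$ large.

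Given a test function $g$, we write $\bar g=\int g\,d\mu$ and define
\begin{equation*}
t(N)=\frac{N}{L^2\,|W|\,\Lambda(N|W|)}.
\end{equation*}
By the estimate for $\Lambda$,
\begin{equation}\label{ratio}
\lim_{N\to\infty}\frac{\log N}{t(N)}=0.
\end{equation}
The first lemma shows that observations of $g$ at any $N$ sites are worth $t(N)$ independent observations.

\begin{lem}\label{mgf}
Let $R$ be a shape with $|R|=N$, let $a_\vv\in[-1,1]$, and let
\begin{equation*}
S=\frac1N\sum_{\vv\in R}a_\vv\,(g\circ T^\vv-\bar g).
\end{equation*}
Then $\int e^{sS}\,d\mu\le e^{s^2/(2t(N))}$ for all real $s$. Consequently, for $\eta>0$,
\begin{equation}\label{tail}
\mu(S\ge\eta)\le e^{-\eta^2t(N)/2}.
\end{equation}
\end{lem}

\begin{proof}
The function $S$ depends only on the coordinates in $R+W$. Each of these coordinates lies in at most $|W|$ of the sets $\vv+W$. So for $z,z'\in\BR^{R+W}$ the Cauchy--Schwarz inequality gives
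\begin{equation*}
|S(z)-S(z')|\le\frac LN\sum_{\vv\in R}\big\|(z-z')|_{\vv+W}\big\|_2\le L\sqrt{\frac{|W|}N}\,\|z-z'\|_2.
\end{equation*}
Let $\Sigma$ be the covariance matrix of $(\xi_\vu)_{\vu\in R+W}$. It is symmetric and its absolute row sums are at most $\Lambda(N|W|)$, so $\|\Sigma\|\le\Lambda(N|W|)$. Thus $z\mapsto S(\Sigma^{1/2}z)$ is $t(N)^{-1/2}$-Lipschitz, and the first claim follows from Lemma~\ref{conc}. Markov's inequality with $s=\eta\,t(N)$ gives (\ref{tail}).
\end{proof}

The second lemma is analogous to the tower estimate in \cite{RS}, with $t(|R|)$ in place of the length of the window.

\begin{lem}\label{key}
Every tower $\cP$ with shape $R$ and base $B$ satisfies
\begin{equation*}
\sum_{\vv\in R}\Big|\int_{T^\vv B}(g-\bar g)\,d\mu\Big|\le\sqrt{\frac{2H(\cP)}{t(|R|)}}\le\sqrt{\frac{2\log(|R|+1)}{t(|R|)}}.
\end{equation*}
\end{lem}

\begin{proof}
Write $N=|R|$ and $\beta=\mu(B)$. Define $S$ as in Lemma~\ref{mgf}, with $a_\vv$ the sign of the integral over $T^\vv B$. The left hand side then equals $N\beta\alpha$, where $\alpha=\beta^{-1}\int_BS\,d\mu\ge0$. By Jensen's inequality and Lemma~\ref{mgf},
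\begin{equation*}
e^{s\alpha}\le\frac1\beta\int_Be^{sS}\,d\mu\le\frac1\beta\,e^{s^2/(2t(N))}.
\end{equation*}
Taking $s=\alpha\,t(N)$ gives $\alpha^2\le2\log(1/\beta)/t(N)$. Since $N\beta\le1$,
\begin{equation*}
(N\beta\alpha)^2\le\frac{2N\beta\log(1/\beta)}{t(N)},
\end{equation*}
and (\ref{towerent}) completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{gauss}}

(a) Choose a test function $g$ with $\|1_A-g\|_1<\eta/4$. The levels of a tower are disjoint, so Lemma~\ref{key} gives
\begin{equation*}
\sum_{\vv\in R}\big|\mu(A\cap T^\vv B)-\mu(A)\mu(B)\big|\le2\|1_A-g\|_1+\sqrt{\frac{2\log(|R|+1)}{t(|R|)}}.
\end{equation*}
By (\ref{ratio}) this is less than $\eta$ when $|R|$ is large.

\medskip

For the remaining parts let $\cB$ be a nontrivial factor. Since $T$ is mixing, $\cB$ is nonatomic. Fix $A\in\cB$ with $\mu(A)=1/2$.

\medskip

(b) Suppose the factor has towers $\cP_j$ as in Definition~\ref{rank}. They are also towers for $T$, and
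\begin{equation*}
\frac{\mu(U_j)}2=\int_{U_j}\Big|1_A-\frac12\Big|\,d\mu
\le\int_{U_j}|1_A-\BE(1_A\mid\cP_j)|\,d\mu+\sum_{\vv\in R_j}\Big|\mu(A\cap T^\vv B_j)-\frac{\mu(B_j)}2\Big|.
\end{equation*}
By Lemma~\ref{approx}, the first term on the right tends to $0$ and $|R_j|\to\infty$. By (a), the second term tends to $0$ too. This contradicts $\mu(U_j)\ge a$.

\medskip

(c) The reduction from weights to shapes in this part follows the approach of Dooley and Quas \cite{DQ}. Let $\eta=1/100$ and choose a test function $g$ with $\|1_A-g\|_1<\eta$. By (\ref{ratio}) we can choose $N_0$ so that
\begin{equation}\label{N0}
\sum_{N\ge N_0}Ne^{-\eta^2t(N)/2}<\eta.
\end{equation}
Choose $D\in\cB$ with $\mu(D)=\eta/N_0$, and put $f_1=2\cdot1_A$ and $f_2=1_D/\mu(D)$.

Suppose that (\ref{ateq}) holds for a probability density $\phi$ and probability vectors $\lambda_1,\lambda_2$. Let $x$ be a random point of $X$ with density $\phi$, so that $T^\vv x$ has density $\phi\circ T^{-\vv}$. The approximation of $f_2$ shows that $\BP(T^\vu x\in D)>1-\eta$ for some $\vu$. Hence $D'=T^{-\vu}D$ satisfies
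\begin{equation}\label{small}
\mu(D')=\eta/N_0\qquad\text{and}\qquad\BP(x\notin D')<\eta.
\end{equation}

Next we write $\lambda_1$ as a mixture of uniform distributions. List its support as $\vv_1,\dots,\vv_n$, with weights $\ell_1\ge\dots\ge\ell_n$, and put $\ell_{n+1}=0$. For $1\le N\le n$ let
\begin{equation*}
F_N=\{\vv_1,\dots,\vv_N\}\qquad\text{and}\qquad p_N=N(\ell_N-\ell_{N+1}).
\end{equation*}
The $p_N$ are nonnegative and sum to $1$. Independently of $x$, choose a random index $J$ with $\BP(J=N)=p_N$, and then choose $\vv$ uniformly from $F_J$. The law of $\vv$ is $\lambda_1$. So the density of $y=T^\vv x$ is within $\eta$ of $f_1$ in $L^1$, and therefore
\begin{equation}\label{lawy}
\BE\,g(y)\ge1-3\eta\qquad\text{and}\qquad\BP(y\in E)\le2\mu(E)+\eta\quad\text{for all }E\in\cA.
\end{equation}

Put $C_N=D'$ for $N<N_0$, and for $N\ge N_0$ put
\begin{equation*}
C_N=\Big\{\frac1N\sum_{\vw\in F_N}g\circ T^\vw\ge\bar g+\eta\Big\}.
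\end{equation*}
Let
\begin{equation*}
E=\bigcup_{N=1}^n\ \bigcup_{\vw\in F_N}T^\vw C_N.
\end{equation*}
The $F_N$ are nested, so the terms with $N<N_0$ involve fewer than $N_0$ translates of $D'$. Their union has measure at most $\eta$. By (\ref{tail}) and (\ref{N0}), the union of the other terms also has measure at most $\eta$. Since $x\in C_J$ implies $y\in E$, (\ref{lawy}) gives $\BP(x\in C_J)\le5\eta$.

Together with (\ref{small}), this shows that $x\in D'\setminus C_J$ with probability at least $1-6\eta$. On this event $J\ge N_0$, and so
\begin{equation*}
\BE\big(g(y)\mid x,J\big)=\frac1J\sum_{\vw\in F_J}g(T^\vw x)<\bar g+\eta\le\frac12+2\eta.
\end{equation*}
As $g\le1$, we get $\BE\,g(y)\le\frac12+8\eta$. This contradicts (\ref{lawy}).\qed

\subsection{Proof of Theorem~\ref{poisson}}

Let $f$ be divisible and let $\cR=\{R_j\}$ be a F\o lner sequence of rectangles. We give $\BR^{R_j}$ the normalized inner product $\langle z,z'\rangle=|R_j|^{-1}\sum_\vv z_\vv z'_\vv$, so that
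\begin{equation*}
(\cF z)(\theta)=|R_j|^{-1/2}\sum_{\vv\in R_j}z_\vv\,e(\vv\cdot\theta)
\end{equation*}
defines an isometry into $L^2(\BT^d)$. For $x\in X$ put
\begin{equation*}
\zeta_j(x)=\big(f(T^\vv x)\big)_{\vv\in R_j}\qquad\text{and}\qquad M_j(x)=|\cF\zeta_j(x)|\in L^2(\BT^d).
\end{equation*}
We will show that local rank one keeps $M_j$ close to a single function on a set of measure bounded below, and that divisibility forbids this.

\begin{lem}\label{close}
If $T$ is locally $\cR$ rank one, then there are nonnegative functions $m_j\in L^2(\BT^d)$ such that, for every $\delta>0$,
\begin{equation*}
\liminf_{j\to\infty}\mu\big(\|M_j-m_j\|\le\delta\big)>0.
\end{equation*}
\end{lem}

\begin{proof}
Take towers as in Definition~\ref{rank}. Let $c_j\in\BR^{R_j}$ list the means of $f$ on the levels of $\cP_j$, and let $m_j=|\cF c_j|$. By (\ref{l2}), for large $j$ we have
\begin{equation}\label{base}
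\frac1{\mu(B_j)}\int_{B_j}\|M_j-m_j\|^2\,d\mu\le\frac1{\mu(U_j)}\int_{U_j}|f-\BE(f\mid\cP_j)|^2\,d\mu\le\frac{\delta^2}{16}.
\end{equation}

Choose $0<\epsilon<1$ so that $\int_Ef^2\,d\mu\le a\delta^2/32$ whenever $\mu(E)\le\epsilon$. Let $w_1,\dots,w_d$ be the numbers of points in the sides of $R_j$, and let
\begin{equation*}
V_j=\{\vv\in\BZ^d:0\le v_i\le\epsilon w_i/d\text{ for all }i\}.
\end{equation*}
Then $|V_j|\ge(\epsilon/d)^d|R_j|$. Also $V_j$ lies in a translate of $R_j$, so the sets $T^\vv B_j$, $\vv\in V_j$, are disjoint.

Fix $\vv\in V_j$. Translating a sequence does not change the modulus of its Fourier transform. Hence
\begin{equation*}
\|M_j(T^\vv x)-M_j(x)\|^2\le\frac1{|R_j|}\sum_{\vu\in R_j\triangle(R_j+\vv)}f(T^\vu x)^2.
\end{equation*}
Each of the sets $R_j\setminus(R_j+\vv)$ and $(R_j+\vv)\setminus R_j$ has at most $\epsilon|R_j|$ elements and lies in a translate of $R_j$. So each indexes disjoint translates of $B_j$ with total measure at most $\epsilon$. It follows that
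\begin{equation}\label{shift}
\frac1{\mu(B_j)}\int_{B_j}\|M_j\circ T^\vv-M_j\|^2\,d\mu\le\frac2{\mu(U_j)}\cdot\frac{a\delta^2}{32}\le\frac{\delta^2}{16}.
\end{equation}
By (\ref{base}) and (\ref{shift}), the mean of $\|M_j-m_j\|^2$ on $T^\vv B_j$ is at most $\delta^2/4$. Thus $\|M_j-m_j\|\le\delta$ on at least half of $T^\vv B_j$. Summing over $\vv\in V_j$ gives the lower bound $\frac12a(\epsilon/d)^d$.
\end{proof}

\begin{lem}\label{kappa}
There is a constant $\kappa<1$ such that every centered, square integrable, infinitely divisible complex random variable $Z$ satisfies
\begin{equation*}
\BE|Z|\le\kappa\,(\BE|Z|^2)^{1/2}.
\end{equation*}
\end{lem}

\begin{proof}
If not, there are such variables $Z_n$ with $\BE|Z_n|^2=1$ and $\BE|Z_n|\to1$. Then $|Z_n|\to1$ in $L^2$. A subsequence converges in law to a variable $Z$ with $|Z|=1$, and $\BE Z=0$ by uniform integrability. A weak limit of infinitely divisible laws is infinitely divisible \cite[Lemma 7.8]{Sa}. So for every $k$, the real part of $Z$ has the law of a sum of $k$ independent identically distributed variables. These must take values in $[-1/k,1/k]$, so the real part has variance at most $1/k$. The same holds for the imaginary part. Thus $Z$ is constant, which contradicts $|Z|=1$ and $\BE Z=0$.
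\end{proof}

\begin{lem}\label{far}
Let $\delta=(1-\kappa)/4$. For any nonnegative functions $m_j\in L^2(\BT^d)$,
\begin{equation*}
\lim_{j\to\infty}\mu\big(\|M_j-m_j\|\le\delta\big)=0.
\end{equation*}
\end{lem}

\begin{proof}
Write $m_j=\|m_j\|\,h_j$ with $h_j\ge0$ and $\|h_j\|=1$. The formula
\begin{equation*}
\Psi_j(z)=\int_{\BT^d}h_j\,|\cF z|\,d\theta
\end{equation*}
defines a seminorm on $\BR^{R_j}$ with $\Psi_j(z)\le\|z\|$. On the set where $\|M_j-m_j\|\le\delta$ we have
\begin{equation}\label{large}
\Psi_j(\zeta_j)\ge\|m_j\|-\delta\ge\|\zeta_j\|-2\delta.
\end{equation}
By the mean ergodic theorem, $\|\zeta_j\|\to1$ in measure. On the other hand, $(\cF\zeta_j)(\theta)$ is centered and infinitely divisible for each $\theta$. So Lemma~\ref{kappa} and the Cauchy--Schwarz inequality give
\begin{equation}\label{mean}
\BE\,\Psi_j(\zeta_j)\le\kappa\int_{\BT^d}h_j\,\big(\BE|\cF\zeta_j|^2\big)^{1/2}\,d\theta\le\kappa=1-4\delta.
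\end{equation}
In view of (\ref{large}) and (\ref{mean}), it is enough to prove that $\Var\Psi_j(\zeta_j)\to0$.

Fix $k$. Realize the process $(f\circ T^\vv)$ as a sum $Z^1+\dots+Z^k$ as in the definition of divisibility, and let $\tilde Z^1,\dots,\tilde Z^k$ be further independent copies of $Z^1$. Let $\Delta_i$ be the restriction of $Z^i-\tilde Z^i$ to $R_j$. For each value of $\zeta_j$, the Hahn--Banach theorem gives a vector $u$ with $\langle u,\zeta_j\rangle=\Psi_j(\zeta_j)$ and $\langle u,\cdot\rangle\le\Psi_j$. Then $\|u\|\le1$ and
\begin{equation*}
\Psi_j(\zeta_j)-\Psi_j(\zeta_j-\Delta_i)\le\langle u,\Delta_i\rangle.
\end{equation*}
Moreover $\sum_i\langle u,\Delta_i\rangle^2\le\|\Gamma_j\|$, where $\Gamma_j$ is the $k\times k$ matrix with entries $\langle\Delta_i,\Delta_l\rangle$ and the norm is the operator norm. Lemma~\ref{es} now gives
\begin{equation*}
\Var\Psi_j(\zeta_j)\le\BE\|\Gamma_j\|.
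\end{equation*}
The $2k$ processes are independent and weakly mixing, so they are jointly ergodic. Each has mean $0$ and variance $1/k$. By the mean ergodic theorem along $\cR$, the matrix $\Gamma_j$ converges in $L^1$ to $2/k$ times the identity. Hence $\limsup_j\Var\Psi_j(\zeta_j)\le2/k$, and $k$ was arbitrary.
\end{proof}

Lemmas~\ref{close} and \ref{far} show that $T$ is not locally $\cR$ rank one. The statement about Poisson suspensions follows from Example~\ref{examples}, because for $d=1$ the intervals in Definition~\ref{rank} form a F\o lner sequence by Lemma~\ref{approx}.\qed

\medskip

\noindent{\bf Comment.} Theorem~\ref{gauss} allows all shapes but assumes (\ref{decay}), while Theorem~\ref{poisson} assumes no decay but restricts the shapes. We do not know whether some Gaussian action without decay, or some Poisson suspension, is funny rank one.

\section{The proof of Theorem~\ref{measure}}\label{s:last}

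We take a random image of a very thin Cantor set. This way of producing independent sets that carry measures with decaying Fourier coefficients goes back to Salem and Rudin \cite{Ru}; see also \cite{K}. We give a direct proof of the version we need.

Let $r_k=2^{-k^2}$, so that $\sum_{i>k}r_i\le r_k$. To the nonempty finite binary words $s$ attach independent random vectors $Z_s$, each uniform on $[0,1]^d$. For $\omega\in\{0,1\}^{\mathbb N}$ let $\omega|k$ denote its first $k$ symbols, and put
\begin{equation*}
\Phi(\omega)=\sum_{k\ge1}r_kZ_{\omega|k}\pmod{\BZ^d}.
\end{equation*}
The map $\Phi$ is continuous, so its image $K$ is compact. Let $\sigma_0$ be the image under $\Phi$ of the $(\frac12,\frac12)$ product measure. The theorem follows from the next two lemmas.

\begin{lem}
Almost surely, $K$ is independent and $\sigma_0$ is nonatomic.
\end{lem}

\begin{proof}
Fix distinct words $s_1,\dots,s_m$ of a common length $k_0$, and nonzero integers $q_1,\dots,q_m$. Put $Q=\sum|q_i|$ and $\ell=|q_1|r_{k_0}$. Consider the event that $\sum q_i\Phi(\omega_i)=0$ for some sequences $\omega_i$ beginning with $s_i$.

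Let $k\ge k_0$. On this event there are words $s_i'$ of length $k$, beginning with $s_i$, for which the first coordinate of
\begin{equation*}
\sum_{i=1}^mq_i\sum_{n=1}^kr_nZ_{s_i'|n}
\end{equation*}
is within $Qr_k$ of an integer. Fix the words $s_i'$ and condition on all the vectors except $Z_{s_1}$. This coordinate is then uniform on an interval of length $\ell$, so it is that close to an integer with probability at most $2Qr_k(\ell+1)/\ell$. There are at most $2^{mk}$ choices of the $s_i'$, and $2^{mk}r_k\to0$. So the event has probability zero.

There are countably many such events, and finitely many distinct sequences always have distinct initial words of some common length. Hence, almost surely, $\sum q_i\Phi(\omega_i)\ne0$ for all $m\ge1$, all distinct $\omega_1,\dots,\omega_m$ and all nonzero integers $q_i$. This shows that $K$ is independent. The case $m=2$, $q_1=-q_2=1$ shows that $\Phi$ is injective, so $\sigma_0$ is nonatomic.
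\end{proof}

\begin{lem}
There is $c>0$ such that, almost surely, $|\hat\sigma_0(\vv)|\le\exp(-c\sqrt{\log|\vv|})$ for all sufficiently large $|\vv|$.
\end{lem}

\begin{proof}
For $|\vv|\ge4$ let $k$ be the largest integer with $2^{2k^2}\le|\vv|$. Then
\begin{equation}\label{level}
r_k|\vv|\ge|\vv|^{1/2}\qquad\text{and}\qquad k>\sqrt{\tfrac12\log_2|\vv|}-1.
\end{equation}
Splitting the integral according to $\omega|k$ gives
\begin{equation*}
\hat\sigma_0(\vv)=2^{-k}\sum_{s\in\{0,1\}^k}b_s\,e(r_k\vv\cdot Z_s),
\end{equation*}
where $|b_s|\le1$ and the $b_s$ depend only on the vectors attached to words of length other than $k$. Condition on those vectors. The $2^k$ summands are then independent and bounded by $1$. Integrating in a coordinate where $|v_i|=|\vv|$ shows that each has mean of modulus at most $(\pi r_k|\vv|)^{-1}\le|\vv|^{-1/2}$.

By Hoeffding's inequality \cite[Theorem 2.8]{BLM}, an average of $n$ independent variables with values in $[-1,1]$ differs from its mean by more than $\rho$ with probability at most $2e^{-n\rho^2/2}$. We apply this to the real and imaginary parts, with $n=2^k$ and $\rho^2=2(d+1)2^{-k}\log|\vv|$. It follows that
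\begin{equation}\label{final}
|\hat\sigma_0(\vv)|\le|\vv|^{-1/2}+2\sqrt{2(d+1)2^{-k}\log|\vv|}
\end{equation}
except with probability at most $4|\vv|^{-d-1}$. These probabilities are summable over $\vv$. By the Borel--Cantelli lemma, almost surely (\ref{final}) holds for all but finitely many $\vv$. The lower bound for $k$ in (\ref{level}) now gives the result.
\end{proof}

\end{document}
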